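\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\kg}{\mathfrak g}
\newcommand{\kB}{\mathfrak B}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\d}{\mathrm d}

\title[Amenability of gauge groups]{Non-Abelian cascades and the amenability of gauge groups}
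\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of smooth gauge transformations of a principal bundle with compact structure group over a circle or a closed surface is amenable, and so is the group of continuous maps from any compact space to a compact Lie group. This answers a question of Carey and Grundling for the uniform topology in all dimensions, and for the smooth topology in dimensions one and two. The smooth case remains open in higher dimensions.

In the smooth case, we construct measures which are asymptotically invariant in total variation. At small scales they are made of non-Abelian multiplicative cascades, for which we deduce an integration by parts formula from a closed equation for a two-point function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and main results}
A topological group is amenable if each of its continuous actions on a non-empty compact Hausdorff space preserves a probability measure. For a gauge group, this property allows one to average a state over gauge transformations although there is no Haar measure. With this application in mind, Carey and Grundling \cite{CG} raised the question of whether $C(M,G)$ and $C^\infty(M,G)$ are amenable in their natural topologies, for $M$ a compact manifold and $G=\mathrm U(n)$ or $\SU(n)$. They proved amenability for a weaker topology.

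In dimension one, M.-P. and P. Malliavin \cite{MM} showed that Wiener measures become invariant in the limit of large variance, so that continuous loop groups are amenable. Their theorem underlies Pickrell's invariant measures on completed loop groups \cite{Pickrell}, which are close relatives of the Kac--Moody unitarising measures of \cite{Bav1}. Pestov \cite{Pestov1,Pestov2} later treated loops of finite energy. To the best of our knowledge, the question was open for smooth loops, and in all dimensions greater than one, already for $C(\mathbb S^2,\SU(2))$.

Let $G$ be a compact Lie group and $P\to M$ a smooth principal $G$-bundle. For $0\leq k\leq\infty$, let $\cG^k$ be the group of gauge transformations of $P$ of class $C^k$, with the $C^k$ topology; it equals $C^k(M,G)$ when $P$ is trivial. We write $\psi_*\mu$ for the left translate of a measure, and $\|\cdot\|$ for the total variation norm.

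\begin{theorem}\label{thm:smooth}
Suppose that $M$ is closed, connected and of dimension $1$ or $2$. For each $1\leq k<\infty$, there are Borel probability measures $\mu_N$ on $\cG^k$ such that
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\|\psi_*\mu_N-\mu_N\|=0\qquad\text{for all }\psi\in\cG^\infty.
\end{equation}
Moreover, the group $\cG^\infty$ is amenable.
\end{theorem}

Amenability passes to any topological group in which $\cG^\infty$ embeds continuously with dense image, hence to all the $C^k$ and Sobolev gauge groups. For the uniform topology, we can remove the restriction on the dimension.

\begin{theorem}\label{thm:continuous}
For every compact Hausdorff space $X$ and every compact Lie group $G$, the group $C(X,G)$ is amenable in the uniform topology.
\end{theorem}

One step in the proof of Theorem \ref{thm:smooth} takes a cue from Baverez's construction of a non-Abelian multiplicative chaos \cite{Bav2}. He controls a group-valued field by integrating by parts in each Fourier mode and summing over a basis of the Lie algebra. The non-commutative terms collapse to Casimir operators, which leaves differential equations for the one- and two-point functions, and second moments do the rest. We use a similar collapse, which here comes from It\^o's formula. For a multiplicative cascade in which the scales are multiplied from coarse to fine, the Casimir closes the equation for a two-point function (Proposition \ref{prop:two-point}), and from this equation we deduce an integration by parts formula (Proposition \ref{prop:ipp}).

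We then cover the surface by discs of radius $1/N$ and put an independent cascade on each of them, in the frame provided by a background connection. By the integration by parts formula, the joint law of these frames is Lipschitz in the connection for an $L^2$-type norm, uniformly in $N$. It is therefore enough to find a random connection which is gauge invariant up to a small error in this norm, and a Gaussian one will do. The local frames do not agree on overlaps, but the flat connections that they define can be averaged, and fixing the gauge brings us back to the group.

Theorem \ref{thm:continuous} follows the same local-to-global scheme but does not need the cascade, since constant frames are accurate enough for the uniform topology. There, the work lies in gluing the frames in a uniformly continuous way.

\subsection{Discussion}
Several ingredients have antecedents. The variation of the driving noise in Proposition \ref{prop:ipp} is Bismut's method \cite{Bismut}, with a feedback on the low modes in the spirit of \cite{HM}. Earlier quasi-invariant measures on groups of maps include Driver's heat kernels on loop groups \cite{Driver} and Shavgulidze's measures on diffeomorphism groups \cite{Shavgulidze}. The logarithmic cut-off in Lemma \ref{lem:gauss} is familiar from the Mermin--Wagner theorem \cite{MS}, though we apply it in frequency space, and recurrence has been used to prove amenability of discrete groups and actions in \cite{JM,JS}. In Section \ref{sec:continuous} we rely on a theorem of Calder and Siegel \cite{CS}, and we borrow from the theory of hyperspaces \cite{Woj} the idea that homotopy obstructions disappear when points are replaced by connected sets.

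We do not know whether $C^\infty(M,\SU(2))$ is amenable when $d=\dim M\geq3$. The proof of Theorem \ref{thm:smooth} fails in two places: the right-hand side of \eqref{eq:scaling} acquires a factor $N^{d-2}$, and \eqref{eq:capacity} has no analogue since $\Z^d$ is transient.

Finally, we mention two consequences. If $\phi,\phi'$ are independent samples of $\mu_N$, the law of $\phi\phi'^{-1}$ satisfies \eqref{eq:main} for both left and right translations, which is an analogue of the Malliavins' theorem on surfaces. Theorem \ref{thm:continuous} implies that the unitary group of a unital inductive limit of finite direct sums of algebras $C(X,M_n(\mathbb C))$ is amenable in the norm topology, since it contains a dense increasing union of amenable subgroups.

\section{Preliminaries}

\subsection{Lie groups}
We view $G$ as a closed subgroup of $\SU(n)$ for some $n\geq2$, and equip its Lie algebra $\kg$ with the inner product $\langle x,y\rangle=-\mathrm{Tr}(xy)$. Let $\kB$ be an orthonormal basis of $\kg$. For $G=\SU(n)$, the dual Coxeter number is $\check h=n$, and the Casimir operator of the adjoint representation gives
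\begin{equation}\label{eq:casimir}
\sum_{b\in\kB}[[x,b],b]=-2\check hx,\qquad\sum_{b\in\kB}\langle[x,b],[y,b]\rangle=2\check h\langle x,y\rangle.
\end{equation}

\subsection{Couplings and amenability}\label{subsec:couplings}
Our normalisation of the total variation is $\|m\|=\sup_{|f|\leq1}\int f\,\d m$. Two probability measures $m,m'$ on a complete separable metric space are \emph{$(\eta,\varepsilon)$-close} if their samples can be coupled so as to be within distance $\eta$ with probability at least $1-\varepsilon$. By Strassen's theorem \cite{Strassen}, this holds if and only if $m(E)\leq m'(E^\eta)+\varepsilon$ for all closed sets $E$, where $E^\eta$ is the closed $\eta$-neighbourhood of $E$. In particular, closeness is preserved by mixtures. We write $d_\infty(m,m')$ for the infimum of those $\eta$ for which $m,m'$ are $(\eta,0)$-close.

Abelian and locally finite groups are amenable, and amenability is stable under extensions. We will use the following standard criterion.

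\begin{lemma}\label{lem:criterion}
Let $\Gamma$ be a Polish group. Suppose that for every finite $F\subset\Gamma$, every neighbourhood $U$ of the identity and every $\varepsilon>0$, there is a probability measure on $\Gamma$ with the following property: for each $\psi\in F$, two samples $\phi,\phi'$ can be coupled so that $\phi'\in U\psi\phi$ with probability at least $1-\varepsilon$. Then $\Gamma$ is amenable.
\end{lemma}
\begin{proof}
Let $\Gamma$ act on a compact space $\Omega$, fix $o\in\Omega$, and set $\lambda(f)=\E f(\phi o)$ for $f\in C(\Omega)$. For $\psi\in F$,
\[|\lambda(f\circ\psi)-\lambda(f)|\leq\sup_{u\in U}\|f\circ u-f\|_\infty+2\varepsilon\|f\|_\infty.\]
By compactness of $\Omega$, the supremum tends to $0$ as $U$ shrinks. Hence any weak-$*$ cluster point of the states $\lambda$ along the net $(F,U,\varepsilon)$ is invariant.
\end{proof}

\subsection{Connections and gauge fixing}
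Let $M$ be closed and connected, let $1\leq k<\infty$, and let $\cA^{k-1}$ be the affine space of $C^{k-1}$ connections on $P$. The Polish group $\cG^k$ contains $\cG^\infty$ as a dense subgroup and acts continuously on $\cA^{k-1}$. In a local trivialisation,
\begin{equation}\label{eq:action}
\psi\cdot A=\Ad_\psi A-\d\psi\,\psi^{-1}.
\end{equation}
This action is affine at each point of $M$, so it commutes with the gluing of local connections by a partition of unity.

\begin{lemma}\label{lem:fixing}
For every probability measure $m$ on $\cA^{k-1}$, there is a probability measure $\mu$ on $\cG^k$ such that $\|\psi_*\mu-\mu\|\leq\|\psi_*m-m\|$ for all $\psi\in\cG^k$.
\end{lemma}
\begin{proof}
Fix $x_0\in M$ and let $\cG^k$ act on $Z=\cA^{k-1}\times P_{x_0}$. Locally, the relation $A'=\psi\cdot A$ reads
\begin{equation}\label{eq:ode}
\d\psi=\psi A-A'\psi.
\end{equation}
If $A'=A$ and $\psi(x_0)=1$, uniqueness for this equation along paths gives $\psi=1$, so the action on $Z$ is free. If $\psi_j\cdot A$ converges in $\cA^{k-1}$, then \eqref{eq:ode} bounds $\d\psi_j$, so a subsequence of $(\psi_j)$ converges uniformly. Using \eqref{eq:ode} repeatedly, it converges in $C^k$. Thus the orbits in $Z$ are closed.

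An equivalence relation on a Polish space has a Borel transversal $T$ whenever its classes are closed and saturations of open sets are Borel \cite[Theorem 12.16]{Kechris}. This applies here. The action map $\cG^k\times T\to Z$ is then a Borel bijection of standard Borel spaces, so its inverse is Borel \cite[Corollary 15.2]{Kechris}. The first component of the inverse is an equivariant map $Z\to\cG^k$. We take for $\mu$ the image under this map of the product of $m$ with the uniform measure on $P_{x_0}$, the latter being $\cG^k$-invariant.
\end{proof}

\section{Proof of Theorem \ref{thm:smooth}}

Until Section \ref{subsec:end}, we take $G=\SU(n)$ and work with the trivial bundle over $\T^2=(\R/2\pi\Z)^2$, equipped with its Haar probability measure. We fix $k\geq1$ and set $s=k+4$. For $N\geq1$, we use the rescaled Sobolev norms
\[\|u\|_{j,N}^2:=\sum_{p\in\Z^2}\max(1,|p|/N)^{2j}\,|\hat u(p)|^2,\qquad\|u\|_j:=\|u\|_{j,1}.\]
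Constants denoted $C$ or $c$ may depend on $n$ and $k$, but never on $N$.

\subsection{The cascade}
Let $Q_t$ be the projection onto the Fourier modes $|p|\leq e^t$, of which there are at most $9e^{2t}$ for $t\geq0$. Let $(W_t)_{t\geq0}$ be a cylindrical Brownian motion in $L^2(\T^2;\kg)$, and set
\[Y_t:=\int_0^te^{-sr}Q_r\,\d W_r,\qquad K_t(x):=e^{-2st}\sum_{|q|\leq e^t}e^{iq\cdot x}.\]
The components of $Y$ in the basis $\kB$ are independent, and each has bracket $K_t(x-y)\d t$ between the points $x$ and $y$. Let $g_0$ be a constant map with Haar distributed value, independent of $W$. The cascade is the solution of
\begin{equation}\label{eq:sde}
\d g_t=g_t\circ\d Y_t=g_t\,\d Y_t+\tfrac12K_t(0)\,g_t\sum_{b\in\kB}b^2\,\d t.
\end{equation}
For $s=1$, the field $Y_\infty$ would be $\log$-correlated, as in multiplicative chaos. With our value of $s$, no renormalisation is needed.

Indeed, the space $H^{k+2}$ of matrix-valued Sobolev functions is an algebra contained in $C^k$. The operator $u\mapsto g\,e^{-st}Q_tu$ from $L^2$ to $H^{k+2}$ has Hilbert--Schmidt norm at most $Ce^{(k+3-s)t}\|g\|_{k+2}=Ce^{-t}\|g\|_{k+2}$, and $K_t(0)\leq9e^{-2t}$. Hence the linear equation \eqref{eq:sde} has a unique solution in $H^{k+2}$, and $\sup_t\E\|g_t\|_{k+2}^2<\infty$ by Gr\"onwall's lemma. By the same bounds, $g_t$ converges in mean square in $H^{k+2}$ to a limit $g_\infty$. The Stratonovich form of the equation shows that $g_t$ takes values in $G$. We denote by $\nu$ the law of $g_\infty$ on $C^k(\T^2,G)$. By the choice of $g_0$, it is invariant under left multiplication by constants.

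\subsection{The two-point function}
Fix $\xi\in H^s(\T^2;\kg)$. We want to reproduce the infinitesimal left translation by $\xi$ by adding a drift to $Y$. To this end, define
\begin{equation}\label{eq:control}
\zeta_t=\xi-\int_0^t\Ad_{g_r}v_r\,\d r,\qquad\xi_t=\Ad_{g_t}^{-1}\zeta_t,\qquad v_t=2s\,Q_t\xi_t.
\end{equation}
Here $v$ will be the drift, and $\zeta_t$ is the part of $\xi$ which has not been produced by time $t$. For each sample of $g$, \eqref{eq:control} is a linear differential equation for $\zeta$ in $C^0(\T^2;\kg)$, whose coefficient has norm at most $18se^{2t}$. Its solution is therefore adapted, and bounded by a deterministic constant on each compact time interval.

\begin{proposition}\label{prop:two-point}
The two-point function $\Gamma_t(x,y):=\E\langle\xi_t(x),\xi_t(y)\rangle$ satisfies
\begin{equation}\label{eq:two-point}
\partial_t\Gamma_t=-2\check h\big(K_t(0)-K_t(x-y)\big)\Gamma_t-2s\,(Q_t\otimes\mathrm{Id}+\mathrm{Id}\otimes Q_t)\Gamma_t
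\end{equation}
for almost every $t$. Moreover,
\begin{equation}\label{eq:bounds}
\E\int_0^\infty e^{2st}\|v_t\|_{L^2}^2\,\d t\leq C\|\xi\|_s^2\qquad\text{and}\qquad\lim_{t\to\infty}\E\|\zeta_t\|_\infty^2=0.
\end{equation}
\end{proposition}
\begin{proof}
At each point of $\T^2$, the first identity of \eqref{eq:casimir} gives
\[\d\xi_t=[\xi_t,\circ\,\d Y_t]-v_t\,\d t=[\xi_t,\d Y_t]-\check hK_t(0)\xi_t\,\d t-v_t\,\d t.\]
By the second identity, the bracket term in It\^o's formula for $\langle\xi_t(x),\xi_t(y)\rangle$ is $2\check hK_t(x-y)\langle\xi_t(x),\xi_t(y)\rangle\d t$. The stochastic integrals have bounded integrands on compact time intervals, so taking expectations yields \eqref{eq:two-point}.

Integrating against $e^{-ip\cdot(x-y)}$, we find that $\gamma_t(p):=\E|\hat\xi_t(p)|^2$ solves
\begin{equation}\label{eq:walk}
\dot\gamma_t(p)=2\check he^{-2st}\sum_{|q|\leq e^t}\big(\gamma_t(p-q)-\gamma_t(p)\big)-4s\,\mathbf 1_{|p|\leq e^t}\gamma_t(p),
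\end{equation}
with $\gamma_0(p)=|\hat\xi(p)|^2$. This is the forward equation of a random walk on $\Z^2$ which is killed inside a growing disc. For $\Lambda>1$, put
\[w_t(p)=\min\big(\Lambda,\max(e^t,|p|)^{2s}\big),\]
\[L_t=\sum_pw_t(p)\gamma_t(p),\qquad D_t=\sum_{|p|\leq e^t}w_t(p)\gamma_t(p).\]
We have $\partial_tw_t(p)\leq2s\,\mathbf 1_{|p|\leq e^t}w_t(p)$, and $w_t(p+q)\leq4^sw_t(p)$ for $|q|\leq e^t$. Since the weights are bounded and $\sum_p\gamma_t(p)$ is locally bounded in $t$, we may sum \eqref{eq:walk} against $w_t$, and we get
\[\dot L_t\leq18\check h\,4^se^{(2-2s)t}L_t-2sD_t.\]
The coefficient of $L_t$ is integrable on $\R_+$, so for all $T$,
\[L_T+2s\int_0^TD_t\,\d t\leq CL_0\leq C\|\xi\|_s^2.\]
By monotone convergence, this also holds with $\Lambda=\infty$. In that case $e^{2st}\E\|v_t\|^2_{L^2}=4s^2D_t$, which proves the first claim of \eqref{eq:bounds}. The second follows from the Cauchy--Schwarz inequality:
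\[\E\|\zeta_T\|_\infty^2=\E\|\xi_T\|_\infty^2\leq L_T\sum_p\max(e^T,|p|)^{-2s}\underset{T\to\infty}{\longrightarrow}0.\qedhere\]
\end{proof}

\subsection{Integration by parts}
A cylinder function is a smooth function of the values of $g$ at finitely many points. For such a function, we write $\cJ_\xi f(g)=\frac{\d}{\d\epsilon}\big|_{\epsilon=0}f(e^{\epsilon\xi}g)$.

\begin{proposition}\label{prop:ipp}
For each $\xi\in H^s(\T^2;\kg)$, there is a centred random variable $\cS_\xi$ with $\E\cS_\xi^2\leq C\|\xi\|_s^2$ such that, for all cylinder functions $f$,
\begin{equation}\label{eq:ipp}
\E[\cJ_\xi f(g_\infty)]=\E[f(g_\infty)\cS_\xi].
\end{equation}
Moreover, for all $m\geq1$ and $\xi^1,\dots,\xi^m\in H^s(\T^2;\kg)$, with $C$ independent of $m$,
\begin{equation}\label{eq:product}
\Big\|\bigotimes_{j=1}^m(e^{\xi^j})_*\nu-\nu^{\otimes m}\Big\|^2\leq C\sum_{j=1}^m\|\xi^j\|_s^2.
\end{equation}
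\end{proposition}
\begin{proof}
Let $u_t=e^{st}v_t$ and $\cS_T=\int_0^T\langle u_t,\d W_t\rangle$. By \eqref{eq:bounds}, $\cS_T$ converges in $L^2$ to a centred variable $\cS_\xi$ with the announced bound.

Fix $T<\infty$. Since $v_t$ lies in the range of $Q_t$, adding the drift $\epsilon u$ to $W$ adds the drift $\epsilon v$ to $Y$. The corresponding solution of \eqref{eq:sde} is $h_t^\epsilon g_t$, where $\dot h_t^\epsilon=\epsilon h_t^\epsilon\Ad_{g_t}v_t$ and $h_0^\epsilon=1$. As $u$ is adapted and bounded on $[0,T]$, Girsanov's theorem gives
\[\E\Big[f(h_T^\epsilon g_T)\exp\Big(-\epsilon\cS_T-\frac{\epsilon^2}2\int_0^T\|u_t\|_{L^2}^2\d t\Big)\Big]=\E f(g_T).\]
By \eqref{eq:control}, $h_T^\epsilon=1+\epsilon(\xi-\zeta_T)+O(\epsilon^2)$, with a deterministic bound on the remainder. Differentiating at $\epsilon=0$, we obtain
\[\E[\cJ_{\xi-\zeta_T}f(g_T)]=\E[f(g_T)\cS_T].\]
We have $|\cJ_{\zeta_T}f|\leq C_f\|\zeta_T\|_\infty$, so \eqref{eq:ipp} follows from \eqref{eq:bounds} as $T\to\infty$.

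Now take $m$ independent cascades $g^j$ and the associated variables $\cS^j=\cS_{\xi^j}$. Let $f$ be a cylinder function of $m$ maps with $|f|\leq1$, and let $f_t$ be its composition with the left translation by $(e^{t\xi^j})_j$. Applying \eqref{eq:ipp} to $f_t$ in each variable,
\[\Big|\frac{\d}{\d t}\E f_t(g^1_\infty,\dots,g^m_\infty)\Big|=\Big|\E\Big[f_t(g^1_\infty,\dots,g^m_\infty)\sum_j\cS^j\Big]\Big|\leq\Big(\sum_j\E(\cS^j)^2\Big)^{1/2},\]
because the $\cS^j$ are independent and centred. We integrate over $t\in[0,1]$ and take the supremum over $f$. This computes the total variation, since evaluation maps generate the Borel $\sigma$-algebra of $C^k(\T^2,G)$.
\end{proof}

\subsection{Local frames}
Let $\D$ be the closed unit disc, viewed as a subset of $\T^2$, and let $\nu_\D$ be the image of $\nu$ under restriction to $\D$. For a smooth connection $A=A_1\d y_1+A_2\d y_2$ on $\D$, the radial parallel transport $\tau(A):\D\to G$ is the value at $t=1$ of the solution of
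\[\partial_tu_t(y)=-\big(y_1A_1(ty)+y_2A_2(ty)\big)u_t(y),\qquad u_0=1.\]
This is a linear equation in the Banach algebra of matrix-valued $C^s$ functions. Hence $\tau$ is bounded and Lipschitz on bounded sets for the $C^s$ norms. By \eqref{eq:action}, we also have $\tau(\psi\cdot A)=\psi\,\tau(A)\,\psi(0)^{-1}$.

For an integer $N\geq3$, let $V_N\subset\T^2$ be the square grid of mesh $2\pi/(10N)$. For $x\in V_N$, define $\iota_x:\D\to\T^2$ by $\iota_x(y)=x+y/N$. The interiors of the discs $\iota_x(\D)$ cover $\T^2$ with bounded multiplicity. The group $C^\infty(\T^2,G)$ acts on families of frames $(\phi_x)\in C^k(\D,G)^{V_N}$ by $\phi_x\mapsto(\psi\circ\iota_x)\phi_x$. To a smooth connection $A$ on $\T^2$, we attach the following law on such families:
\[\Pi_A:=\bigotimes_{x\in V_N}\tau(\iota_x^*A)_*\nu_\D.\]
The covariance of $\tau$ and the invariance of $\nu_\D$ under constants give
\begin{equation}\label{eq:covariance}
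\psi_*\Pi_A=\Pi_{\psi\cdot A}.
\end{equation}
We say that $A$ is \emph{$\kappa$-bounded} if $\|\iota_x^*A\|_{C^s(\D)}\leq\kappa$ for all $x\in V_N$. Note that the components of $\iota_x^*A$ are $N^{-1}A_j(x+y/N)$.

\begin{lemma}\label{lem:frames}
If $A$ and $A'$ are $\kappa$-bounded, then $\|\Pi_A-\Pi_{A'}\|\leq C_\kappa\|A-A'\|_{s+2,N}$.
\end{lemma}
\begin{proof}
Let $\beta=A'-A$. By the Sobolev embedding on $\D$, a change of variables and the bounded multiplicity of the cover,
\begin{equation}\label{eq:scaling}
\sum_{x\in V_N}\|\iota_x^*\beta\|_{C^s}^2\leq C\sum_{x\in V_N}\sum_{|\alpha|\leq s+2}N^{-2|\alpha|}\int_{\iota_x(\D)}|\partial^\alpha\beta|^2\leq C\|\beta\|_{s+2,N}^2.
\end{equation}
Here the Jacobian $N^2$ has cancelled the factor $N^{-2}$ coming from the pull-back of a one-form. The claim is trivial unless $\|\beta\|_{s+2,N}$ is smaller than a constant depending on $\kappa$. In that case we can write $\tau(\iota_x^*A)^{-1}\tau(\iota_x^*A')=e^{\xi^x}$, where $\xi^x:\D\to\kg$ satisfies $\|\xi^x\|_{C^s}\leq C_\kappa\|\iota_x^*\beta\|_{C^s}$. Then
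\[\|\Pi_{A'}-\Pi_A\|=\Big\|\bigotimes_x(e^{\xi^x})_*\nu_\D-\bigotimes_x\nu_\D\Big\|.\]
We extend each $\xi^x$ to $\T^2$ with a bounded extension operator for $H^s$, and conclude using \eqref{eq:product} and \eqref{eq:scaling}.
\end{proof}

\subsection{A Gaussian background connection}

\begin{lemma}\label{lem:gauss}
For each $N\geq3$, there is a random smooth connection $B$ on $\T^2$ with the following property. For every $\psi\in C^\infty(\T^2,G)$, there are random smooth connections $B'$, on the same probability space as $B$, and a constant $\kappa$ such that, as $N\to\infty$:
\begin{enumerate}
\item[(i)] $\|\mathrm{Law}(B')-\mathrm{Law}(B)\|\to0$;
\item[(ii)] $\E\|B'-\psi\cdot B\|_{s+2,N}^2\to0$;
\item[(iii)] $B'$ and $\psi\cdot B$ are $\kappa$-bounded with probability tending to $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R=(\log N)^{1/4}$, and let $S$ be the Fourier multiplier with symbol
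\[\chi(p)=\Big(1-\frac{\log\max(1,|p|)}{\log N}\Big)_+.\]
Let $\mathsf W$ be a white noise on $L^2(\T^2;\R^2\otimes\kg)$. Given $\psi$, write $a=-\d\psi\,\psi^{-1}$, and let $O=\Ad_\psi$, which is an orthogonal operator on this space. We define
\[B=RS\mathsf W,\qquad B'=RS(O\mathsf W+R^{-1}a).\]
Since $O\mathsf W$ is a white noise, the Cameron--Martin formula bounds the distance in (i) by $R^{-1}\|a\|_{L^2}$.

For (ii), we write
\[B'-\psi\cdot B=R(SO-OS)\mathsf W+(Sa-a).\]
As $a$ is smooth and $\chi\to1$ pointwise, $\|Sa-a\|_{s+2,N}\leq\|Sa-a\|_{s+2}\to0$. If $q,q'$ are neighbours in $\Z^2$, then
\[|\chi(q')-\chi(q)|\leq\frac{C\,\mathbf 1_{|q|\leq N+1}}{(1+|q|)\log N}.\]
Summing the squares and using the triangle inequality in $\ell^2$, we get for all $m\in\Z^2$
\begin{equation}\label{eq:capacity}
\sum_{q\in\Z^2}|\chi(q+m)-\chi(q)|^2\leq\frac{C|m|^2}{\log N}.
\end{equation}
In Fourier variables, $SO-OS$ has kernel $(\chi(p)-\chi(q))\hat O(p-q)$, which vanishes unless $|p|\leq N+|p-q|$. Therefore
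\[\E\|R(SO-OS)\mathsf W\|_{s+2,N}^2\leq\frac{CR^2}{\log N}\sum_{m\in\Z^2}(1+|m|)^{2s+6}|\hat O(m)|^2.\]
The sum is finite since $\psi$ is smooth, and $R^2/\log N\to0$.

For (iii), each component $f$ of $B$ is a Gaussian trigonometric polynomial with frequencies $|p|\leq N$, whose variance at any point is
\[R^2\sum_p\chi(p)^2=\frac{R^2}{(\log N)^2}\sum_{|p|\leq N}\log^2\frac N{\max(1,|p|)}\leq\frac{CN^2}{(\log N)^{3/2}}.\]
Bernstein's inequality $\|\partial^\alpha f\|_\infty\leq N^{|\alpha|}\|f\|_\infty$ implies that $\|f\|_\infty\leq\max_{V_N}|f|+\frac{2\pi}{10}\|f\|_\infty$, whence $\|f\|_\infty\leq3\max_{V_N}|f|$. A union bound then gives
\[\mathbb P(\|f\|_\infty>N)\leq CN^2e^{-c(\log N)^{3/2}}\to0.\]
By Bernstein's inequality again, $B$ is $C$-bounded with probability tending to $1$. So is $RSO\mathsf W$, which has the same law. Finally, $\psi\circ\iota_x$ is bounded in $C^{s+1}$ and $Sa$ is bounded in $C^s$, uniformly in $N$ and $x$, and (iii) follows.
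\end{proof}

\subsection{Completing the proof}\label{subsec:end}
We first construct asymptotically invariant measures on connections over the torus. Let $\lambda_N=\E\,\Pi_B$. By \eqref{eq:covariance},
\[\|\psi_*\lambda_N-\lambda_N\|\leq\E\|\Pi_{\psi\cdot B}-\Pi_{B'}\|+\|\mathrm{Law}(B')-\mathrm{Law}(B)\|,\]
which tends to $0$ by Lemmas \ref{lem:frames} and \ref{lem:gauss}. Let $(\theta_x)$ be a smooth partition of unity subordinate to the interiors of the discs $\iota_x(\D)$. Viewing $\phi_x$ as a function on $\iota_x(\D)$, the formula
\[(\phi_x)_{x\in V_N}\longmapsto-\sum_{x\in V_N}\theta_x\,\d\phi_x\,\phi_x^{-1}\]
defines a continuous equivariant map from families of frames to $C^{k-1}$ connections. Thus the image $m_N$ of $\lambda_N$ satisfies $\|\psi_*m_N-m_N\|\to0$ for all $\psi\in C^\infty(\T^2,\SU(n))$.

Now let $M$, $P$ and $G\subset\SU(n)$ be as in the theorem. Cover $M$ by the interiors of finitely many closed coordinate discs or intervals $D_j$, trivialise $P$ over each of them, and embed each $D_j$ in $\T^2$. For each $j$, take an independent sample of $m_N$, pull it back to $D_j$, and project its values orthogonally onto $\kg$. Gluing these local connections by a partition of unity gives a law $m'_N$ on $\cA^{k-1}$.

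If $\psi\in\cG^\infty$, its restriction to the contractible set $D_j$ extends to a smooth map $\psi_j:\T^2\to\SU(n)$. The projection onto $\kg$ commutes with the action \eqref{eq:action} of $G$-valued maps, so
\[\|\psi_*m'_N-m'_N\|\leq\sum_j\|(\psi_j)_*m_N-m_N\|\to0.\]
Lemma \ref{lem:fixing} now gives \eqref{eq:main}.

It remains to apply Lemma \ref{lem:criterion} to $\cG^\infty$. Given $F,U,\varepsilon$, there are $k\geq1$ and a symmetric open neighbourhood $V$ of the identity in $\cG^k$ such that $V\psi V\psi^{-1}\cap\cG^\infty\subset U$ for all $\psi\in F$. Fix a sequence in $\cG^\infty$ which is dense in $\cG^k$, and let $\pi(\phi)$ be its first term lying in $V\phi$. This defines a Borel map $\pi:\cG^k\to\cG^\infty$. By \eqref{eq:main}, for $N$ large and each $\psi\in F$, two samples of $\mu_N$ can be coupled so that $\phi'=\psi\phi$ with probability at least $1-\varepsilon$. On this event,
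\[\pi(\phi')\big(\psi\,\pi(\phi)\big)^{-1}\in V\psi V\psi^{-1}\cap\cG^\infty\subset U.\]
Hence $\pi_*\mu_N$ has the required property, and $\cG^\infty$ is amenable.\qed

\section{Proof of Theorem \ref{thm:continuous}}\label{sec:continuous}

Let $G_0$ be the identity component of $G$. The group $C(X,G)/C(X,G_0)$ is locally finite and $C(X,G_0)/C(X,[G_0,G_0])$ is Abelian. We may thus assume that $G$ is connected and semisimple, so that $\pi_1(G)$ is finite. Next, any $m$ elements of $C(X,G)$ lie in the image of a continuous homomorphism $C(G^m,G)\to C(X,G)$. By weak-$*$ compactness, an action preserves a probability measure as soon as each finite set of elements does. It therefore suffices to treat $X=G^m$, and we assume from now on that $X$ is a finite simplicial complex, of dimension $d$.

We equip $G$ with its bi-invariant Riemannian metric and write $\dist$ for the uniform distance between maps. We fix $r>0$ such that $100r$ is less than the injectivity radius. We will put independent Haar variables at the vertices of a fine subdivision of $X$, and then fill in the simplices at random.

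\subsection{Homotopy classes of fillings}
Let $\Delta^n$ be the standard simplex, $n\geq1$. The maps which are homotopic to $1$ relative to $\partial\Delta^n$ form a closed normal subgroup $\cN_n$ of $C(\Delta^n,G)$. Its cosets are the homotopy classes relative to the boundary. We denote the quotient by $\cZ_n$, give it the quotient metric, and write $\partial z$ for the boundary value of $z\in\cZ_n$.

A function $u:\partial\Delta^n\to\kg$ has a conical extension $\mathrm{Ext}\,u$ to $\Delta^n$, which vanishes at the barycentre and is linear along rays. The operator $\mathrm{Ext}$ is linear and preserves the uniform norm. For $\dist(z,z')<50r$, define
\[\mathsf t(z',z)=\exp\big(\mathrm{Ext}\log(\partial z'\,(\partial z)^{-1})\big).\]
The class $z'z^{-1}$ contains a map $e^\xi$ with $\|\xi\|_\infty<50r$, and $\xi$ is linearly homotopic to $\mathrm{Ext}(\xi|_{\partial\Delta^n})$. It follows that
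\begin{equation}\label{eq:transport}
\mathsf t(z',z)\,z=z',\qquad\dist(\mathsf t(z',z),1)=\dist(\partial z,\partial z')=\dist(z,z').
\end{equation}
Moreover, $\mathsf t$ is Lipschitz in $(z',z)$.

\begin{lemma}\label{lem:width}
There is $L=L(n,G)$ such that any two maps in the same class are joined inside this class by an $L$-Lipschitz path $[0,1]\to C(\Delta^n,G)$.
\end{lemma}
\begin{proof}
We use the theorem of Calder and Siegel \cite{CS}: if $Y$ is a finite-dimensional normal space with Stone--\v Cech compactification $\beta Y$, and $K$ is a finite connected complex with finite fundamental group, then restriction $[\beta Y,K]\to[Y,K]$ is a bijection of homotopy classes.

A sequence of null-homotopic maps $u_j:\mathbb S^n\to G$ is a null-homotopic map on $Y=\mathbb N\times\mathbb S^n$, so its extension to $\beta Y$ is null-homotopic. By compactness, the homotopy is continuous in time for the uniform distance. Subdividing it, we see that each $u_j$ is a product of $\ell$ maps within distance $r$ of $1$, with $\ell$ independent of $j$. As the sequence was arbitrary, a single $\ell$ works for all null-homotopic maps $u:\mathbb S^n\to G$.

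Write $u=e^{\xi_1}\cdots e^{\xi_\ell}$ with $\|\xi_i\|_\infty\leq r$, and put $H_t=e^{t\xi_1}\cdots e^{t\xi_\ell}$. If $u$ equals $1$ at a base point $*$, then $H_tH_t(*)^{-1}$ is a $2\ell r$-Lipschitz path of based maps from $1$ to $u$. Identifying $\mathbb S^n$ with $\Delta^n/\partial\Delta^n$ and translating gives the claim.
\end{proof}

\subsection{Random fillings}
In general one cannot choose a representative of $z$ continuously in $z$. We will choose a random one, whose law is continuous for $d_\infty$. The following construction takes the place of convex combinations.

For a finite set $I$, let $K_I$ be the metric graph with vertex set $I$ and one edge of unit length from $i$ to $j$ for each $(i,j)\in I^2$, loops included. For $\lambda\in[0,1]^I$ with $\max_i\lambda_i=1$, put
\[l_{ij}(\lambda)=\big(\min(2\lambda_i-1,2\lambda_j)\big)_+\in[0,1].\]
Let $\omega_\lambda$ be the normalised length measure on the union, over all edges $(i,j)$, of the initial segments of length $l_{ij}(\lambda)$. The total length is at least $1$, and indices with $\lambda_i=0$ play no role.

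\begin{lemma}\label{lem:graph}
The map $\lambda\mapsto\omega_\lambda$ is uniformly continuous for $d_\infty$.
\end{lemma}
\begin{proof}
By compactness, it suffices to prove continuity at a given $\lambda$. Choose $o$ with $\lambda_o=1$. If $l_{ij}(\lambda)>0$, then $\lambda_i>1/2$ and so $l_{oi}(\lambda)=1$. Hence the support $\Sigma$ of $\omega_\lambda$ is connected.

Let $0<\delta<1$ and $\max_i|\lambda'_i-\lambda_i|\leq\delta/4$. We claim that $\supp\omega_{\lambda'}\subset\Sigma^\delta$. Consider an edge with $l_{ij}(\lambda')>0$. If $l_{ij}(\lambda)>0$, the two segments differ in length by at most $\delta/2$. Otherwise $l_{ij}(\lambda')\leq\delta/2$ and $l_{oi}(\lambda)\geq1-\delta/2$. The claim follows in both cases.

Let $c>0$ be a lower bound for the $\omega_\lambda$-mass of balls of radius $\delta$ centred on $\Sigma$. For $\lambda'$ close enough to $\lambda$, we also have $\|\omega_{\lambda'}-\omega_\lambda\|\leq c$. Let $E$ be closed with $\omega_{\lambda'}(E)>0$, so that $E^\delta$ meets $\Sigma$. Either $\Sigma\subset E^{3\delta}$, or by connectedness some point of $\Sigma$ is at distance exactly $2\delta$ from $E$, and then $\omega_\lambda(E^{3\delta})\geq\omega_\lambda(E)+c$. In both cases $\omega_{\lambda'}(E)\leq\omega_\lambda(E^{3\delta})$, so $d_\infty(\omega_{\lambda'},\omega_\lambda)\leq3\delta$ by Strassen's theorem.
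\end{proof}

We call a metric space \emph{tame} if, for every $\delta>0$, its subsets of diameter at most $10r$ can be covered by a bounded number of sets of diameter at most $\delta$. Below, $G$ acts on maps and classes by left multiplication.

\begin{proposition}\label{prop:filling}
Let $Z\subset\cZ_n$ be tame and $G$-invariant. There are probability measures $(m_z)_{z\in Z}$ on $C(\Delta^n,G)$ such that
\begin{enumerate}
\item[(i)] $\supp m_z\subset z$, and $m_{gz}=g_*m_z$ for all $g\in G$;
\item[(ii)] $z\mapsto m_z$ is uniformly continuous for $d_\infty$;
\item[(iii)] $\bigcup_{z\in Z}\supp m_z$ is tame.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a maximal $r$-separated family $(z_i)$ in $Z$, and maps $f_i\in z_i$. By tameness, the sets $I(z)=\{i\,|\,\dist(z,z_i)\leq3r\}$ have bounded cardinality. For $\dist(z,z_i)\leq6r$, put $f_i(z)=\mathsf t(z,z_i)f_i\in z$. Whenever $\dist(z_i,z_j)\leq6r$, Lemma \ref{lem:width} provides an $L$-Lipschitz path $\gamma_{ij}$ from $f_i$ to $f_j(z_i)$ inside $z_i$.

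For $i,j\in I(z)$, the path $\mathsf t(z,z_i)\gamma_{ij}$ lies in $z$ and starts at $f_i(z)$. By \eqref{eq:transport}, it ends within distance $12r$ of $f_j(z)$. We continue it to $f_j(z)$ along pointwise geodesics, which does not change the boundary value, and we run each of the two parts in time $1/2$. Together, these paths define a map $\gamma_z:K_{I(z)}\to z$. On each edge, it is Lipschitz jointly in $z$ and in the position along the edge, with a uniform constant.

Put $\lambda_i(z)=\min(1,(2-\dist(z,z_i)/r)_+)$. By maximality of the family $(z_i)$, we have $\max_i\lambda_i(z)=1$, and we can define $\tilde m_z=(\gamma_z)_*\omega_{\lambda(z)}$. If $\dist(z,z')\leq r$, both $\lambda(z)$ and $\lambda(z')$ vanish outside $I(z)\cap I(z')$. Lemma \ref{lem:graph} therefore shows that $z\mapsto\tilde m_z$ is uniformly continuous for $d_\infty$. Let $g_z$ be the value of $\partial z$ at the first vertex, and set $m_z=(g_z)_*\tilde m_{g_z^{-1}z}$. Since $z\mapsto g_z$ is Lipschitz and equivariant, (i) and (ii) hold.

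For (iii), consider a subset of the union with diameter at most $10r$, and let $\delta>0$. The classes of its elements form a subset of $Z$ with diameter at most $10r$. By tameness and (ii), the latter splits into a bounded number of pieces, on each of which the supports of the $m_z$ are within Hausdorff distance $\delta$ of one another. Each support is contained in a bounded number of curves of bounded length, hence in a bounded number of balls of radius $\delta$. This proves (iii).
\end{proof}

\subsection{Completing the proof}
We define tame $G$-invariant sets $T_n\subset C(\Delta^n,G)$ recursively, starting from $T_0=G$. Let $Z_n$ be the set of classes $z\in\cZ_n$ such that the restriction of $\partial z$ to each face belongs to $T_{n-1}$, faces being identified with $\Delta^{n-1}$ by the order of their vertices. By \eqref{eq:transport}, $Z_n$ is tame. Proposition \ref{prop:filling} gives measures $(m_z)_{z\in Z_n}$ with a non-decreasing modulus of continuity $\varpi_n$, and we let $T_n$ be the union of their supports. These objects depend only on $G$ and $n$.

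Fix a finite set $F\subset C(X,G)$ and $0<\varepsilon<r$. For $\eta>0$, define
\[\eta_0=0,\qquad\eta_n=\eta_{n-1}+\eta+\varpi_n(\eta_{n-1}+\eta),\]
and choose $\eta$ so small that $\eta_d\leq\varepsilon$. Then subdivide $X$ so that each $\psi\in F$ oscillates by at most $\eta$ on each simplex, and order the vertices. Let $X^n$ be the $n$-skeleton, and let $R_n\subset C(X^n,G)$ be the subgroup of maps which extend to $X$. By the homotopy extension property, $R_n$ is a union of path components; in particular $R_0=G^{X^0}$.

We construct by induction probability measures $\rho_n$ on $R_n$ such that
\begin{enumerate}
\item[(a)] almost surely, the restriction of a sample to each $n$-simplex lies in $T_n$;
\item[(b)] $\psi_*\rho_n$ and $\rho_n$ are $(\eta_n,n\varepsilon)$-close for all $\psi\in F$.
\end{enumerate}
For $\rho_0$ we take the Haar measure. Suppose that $\rho_{n-1}$ has been constructed.

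\smallskip
\textbf{Choice of the homotopy classes.} Let $\tilde R_n$ be the quotient of $R_n$ by the maps which equal $1$ on $X^{n-1}$ and belong to $\cN_n$ on each $n$-simplex. An element $z\in\tilde R_n$ consists of a map on $X^{n-1}$ and a class $z_\sigma\in\cZ_n$ for each $n$-simplex $\sigma$. Restriction is a surjective homomorphism $\tilde R_n\to R_{n-1}$. Its kernel $H$ is a subgroup of a finite power of $\pi_n(G)$, so it is countable and Abelian. Conical extension provides continuous local sections, from which we get a global Borel section $\mathsf s$.

For $\psi\in F$, let $(\phi,\phi')$ be a coupling of two samples of $\rho_{n-1}$ given by (b). On the event that $e=\phi'(\psi\phi)^{-1}$ is within distance $\eta_{n-1}$ of $1$, extend $\log e$ conically to $X^n$, call the exponential of this extension $\bar e$, and put
\[c=\mathsf s(\phi')^{-1}\,\bar e\,\psi\,\mathsf s(\phi)\in H.\]
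Off this event, put $c=1$. Applying dominated convergence along a F\o lner sequence of $H$, we find a finite set $\Phi\subset H$ such that $\E|c\Phi\setminus\Phi|\leq\varepsilon|\Phi|$ for each $\psi\in F$.

We set $z=\mathsf s(\phi)h$, with $h$ uniform in $\Phi$ and independent of $\phi$. Conditionally on $(\phi,\phi')$, two uniform elements $h,h'$ of $\Phi$ can be coupled so that $h'=ch$ whenever $ch\in\Phi$. Then $z'=\mathsf s(\phi')h'$ has the law of $z$, and
\begin{equation}\label{eq:classes}
z'=\bar e\,\psi\,z,\qquad\dist(\bar e,1)\leq\eta_{n-1},
\end{equation}
with probability at least $1-n\varepsilon$.

\smallskip
\textbf{Choice of the fillings.} By (a), each $z_\sigma$ lies in $Z_n$. Given $z$, we extend $\phi$ to $X^n$ by independent samples of the measures $m_{z_\sigma}$, and we let $\rho_n$ be the law of the result. It is carried by $R_n$ and satisfies (a).

Suppose that \eqref{eq:classes} holds, and let $g_\sigma$ be the value of $\psi$ at a vertex of $\sigma$. Then $\dist(z'_\sigma,g_\sigma z_\sigma)\leq\eta_{n-1}+\eta$, so Proposition \ref{prop:filling} gives
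\[d_\infty\big(m_{z'_\sigma},(\psi|_\sigma)_*m_{z_\sigma}\big)\leq\varpi_n(\eta_{n-1}+\eta)+\eta\leq\eta_n.\]
The corresponding couplings succeed almost surely, so we can use them on all simplices at once with no loss. On $X^{n-1}$, the distance is at most $\eta_{n-1}\leq\eta_n$. Since closeness is preserved by mixtures, $\rho_n$ satisfies (b).

\smallskip
For $n=d$, we obtain a probability measure on $C(X,G)$ which is $(\varepsilon,d\varepsilon)$-close to its translate by each $\psi\in F$. As $F$ and $\varepsilon$ were arbitrary, Lemma \ref{lem:criterion} shows that $C(X,G)$ is amenable.\qed

\end{document}
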